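\documentclass[11pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\newcommand{\ed}{\mathit{ed}}
\newcommand{\var}{\mathit{var}}
\newcommand{\dist}{\mathit{dist}}
\newcommand{\len}{\mathit{len}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\XX}{\mathcal{X}}

\title{Approximating edit distance on grammar-based compressed texts
in time nearly independent of their length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We give randomized algorithms that approximate the edit distance of strings
represented by straight line programs (SLPs).
For SLPs of total size $n$ that derive strings of total length $N$, and any
constant $\epsilon>0$, the first algorithm achieves a factor of
$(\log N)^{O(1/\epsilon^3)}$ in $O(n^2N^{\epsilon})$ time.
The second achieves a factor of $2^{O(\sqrt{\log N}\log\log N)}$ in
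$nN^{o(1)}$ time.
Both reduce the search for good alignments to lattice problems of dimension
$O(\log N)$, and both yield an index that estimates the distance between any
two $q$-grams of the text, for every $q$.
Earlier algorithms with a subpolynomial approximation factor spend a fixed
power of $N$ in the worst case, however well the strings compress.
\end{abstract}

\section{Introduction}

Repetitive texts are kept in compressed form, and one would like to analyze
them at a cost governed by the compressed size.
The usual model is the straight line program (SLP), a grammar that derives
exactly one string. It covers the Lempel--Ziv family up to a logarithmic
factor~\cite{rytter}. An SLP of size $n$ can derive a string whose length $N$
is exponential in $n$, so any fixed power of $N$ in a running time can outweigh
the size of the input.

Goto, Bannai, Inenaga and Takeda~\cite{goto} showed that the $q$-gram
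frequencies of such a string can be computed in time linear in a quantity that
is at most $N$ and is $O(qn)$. These statistics are used to mine and classify
strings. We consider the standard measure for comparing strings, the edit
distance, for which compression has helped much less.
A line of work~\cite{clz,hermelin,tiskin,gawrychowski} led to an exact
algorithm with running time $\tilde O(nN)$.
Abboud et al.~\cite{abbk} asked whether a bound such as $O(n^2N^{0.1})$ is
possible. Under the Strong Exponential Time Hypothesis they ruled this out for
the longest common subsequence, and Ganesh et al.~\cite{gkls} did the same for
the edit distance.

Ganesh et al.\ therefore asked which relaxations avoid the lower bound, and
gave a $(1+\epsilon)$-approximation in $\tilde O(n^{4/3}N^{2/3})$ time for
constant $\epsilon$. A distance $k$ can also be found exactly in
$\tilde O(n+k^2)$ time (see~\cite{gkls}).
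On uncompressed strings, one can achieve a factor of
$2^{\tilde O(\sqrt{\log N})}$ in $N^{1+o(1)}$ time~\cite{ao}, and a
polylogarithmic~\cite{ako} or constant~\cite{an} factor in $O(N^{1+\epsilon})$
time. A recent preprint~\cite{openai} gives a factor of $1+\epsilon$ in
$N^{1+o(1)}$ time. To our knowledge, every earlier method with an $N^{o(1)}$
factor takes $N^{\Omega(1)}$ time in the worst case, with an exponent bounded
away from zero, even if $n$ is polylogarithmic in $N$.

In this paper, we make the exponent of $N$ arbitrarily small.
We obtain a polylogarithmic approximation in $O(n^2N^{\epsilon})$ time
(Theorem~\ref{thm:polylog}). We also obtain a
$2^{O(\sqrt{\log N}\log\log N)}$-approximation in $nN^{o(1)}$ time
(Theorem~\ref{thm:linear}), which is the time needed to read the input, up to
the $N^{o(1)}$ factor. The results are theoretical, and whether a constant
factor is possible in $n^{O(1)}N^{\epsilon}$ time is left open.

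We start from the fact, used in~\cite{goto}, that every $q$-gram has an
occurrence across one of $O(n)$ positions. This bounds the number of regions
to be compared at each scale, but two regions still have exponentially many
relative shifts. By the triangle inequality, the good shifts are approximately
closed under $x-y+z$. We describe them by generators and by characters, and
pass between the two by lattice reduction. Each such passage loses a
polylogarithmic factor. The main new step (Section~\ref{sec:tables}) makes the
losses over $\epsilon\log N$ consecutive scales add up instead of multiplying.

Several ingredients come from earlier work. Comparing blocks recursively up to
small shifts is due to Ostrovsky and Rabani~\cite{or}, and re-embedding through
a sparse graph at each scale to Andoni and Onak~\cite{ao}. Charging shifts on a
tree and sampling precisions are from Andoni, Krauthgamer and Onak~\cite{ako}.
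Imposing random constraints that a good solution probably satisfies resembles
the nearest codeword algorithm of~\cite{bk}. Random dual vectors certify
distance to a lattice in~\cite{ar}. Bohr sets and dissociated sets are standard
in additive combinatorics~\cite{tv}.

\section{Preliminaries}

\subsection{Strings, Windows, and Edit Distance}

Let $T$ be a string of length $N$, and let $L=\lceil\log N\rceil$, with
logarithms in base $2$. We assume that $N$ is sufficiently large, and use a
word RAM with words of at least $L$ bits. \emph{With high probability} (w.h.p.)
means with probability $1-N^{-c}$ for a sufficiently large constant $c$.
Random reals are drawn with $L^{O(1)}$ bits.

We extend $T$ in both directions by a new character, and write $T[i:j)$ for the
substring at positions $i,\ldots,j-1$. The edit distance $\ed(S,S')$ is the
least number of insertions, deletions and substitutions that turn $S$ into
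$S'$. It is a metric and is subadditive under concatenation. It does not
increase when the first characters, or the last characters, of both strings are
removed.

The \emph{window} of radius $R$ at $p$ is $T[p-R:p+R)$. Let $e_R(p,p')$ be the
edit distance between the windows of radius $R$ at $p$ and $p'$. Then
\begin{equation}\label{eq:basic}
 e_{R'}(p+x,p'+x)\le e_R(p,p')\ \mbox{ if } R'+|x|\le R,
 \qquad e_R(p,p+x)\le 2|x| .
\end{equation}

The next lemma relates two scales. Let $R'=BR$ for an integer $B\ge4$, and let
$c_i=(2i-1)R-2R'$ for $1\le i\le 2B$. The windows of radius $R$ at $p+c_i$,
called \emph{blocks}, partition the window of radius $2R'$ at $p$. For
$y\in\ZZ^{2B}$, let $\var(y)=\sum_i|y_i-y_{i-1}|$, where $y_0=0$.

\begin{lemma}\label{lem:blocks}
(a) For every $y$,
$e_{2R'}(p,p')\le 2\var(y)+\sum_i e_R(p+c_i,p'+c_i+y_i)$.

(b) If $e_{3R'}(p,p')\le\kappa$, then some $y$ has $\var(y)\le\kappa$ and
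$\sum_i e_{4R}(p+c_i,p'+c_i+y_i)\le 8\kappa$.
\end{lemma}
\begin{proof}
(a) Start at $p'-2R'$, read the blocks at $p'+c_i+y_i$ in order, jumping when
necessary, and finally jump to $p'+2R'$. The forward jumps have total length
$(\var(y)+|y_{2B}|)/2\le\var(y)$. Hence all but $\var(y)$ positions of the
window at $p'$ are read when they are first passed, and this happens in
increasing order. The string read has the same length as that window, so it is
within distance $2\var(y)$ of it. Now use subadditivity.

(b) Fix an optimal alignment of the two windows of radius $3R'$. The window of
radius $4R$ at $p+c_i$ lies in the first. Say that it is aligned, with $k_i$
edits, to a substring that starts at $p'+c_i+y_i-4R$. The offset changes only
at edits, so $\var(y)\le\kappa$. The length of the substring is within $k_i$ of
$8R$, so the $i$-th term is at most $2k_i$. Each edit is counted at most four
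times.\qed
\end{proof}

\subsection{Straight Line Programs}

An SLP of size $n$ is a list of rules $X_i\rightarrow a$ or
$X_i\rightarrow X_{\ell(i)}X_{r(i)}$ for $1\le i\le n$, where $a$ is a
character and $\ell(i),r(i)<i$. It represents the string $T$ derived from
$X_n$. We assume that every variable is used, so $n\le 2N$. In $O(n)$ time, an
SLP can be turned into an equivalent one of size $O(n)$ and height
$O(L)$~\cite{gjl}. The following is the stabbing argument of~\cite{goto}; see
also~\cite{kp}.

\begin{lemma}\label{lem:anchors}
In $O(n)$ time we can choose $O(n)$ positions, called anchors, with the
following property. Given $p$ and $R$, we can find in $O(L)$ time a position
$\hat p$ within distance $R$ of an anchor such that $e_R(p,\hat p)=0$.
\end{lemma}
\begin{proof}
Take the two ends of $T$ and, for one occurrence of each variable, the boundary
between its children. For a window inside $T$, descend to the deepest node of
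the derivation tree that contains it, and move to the chosen occurrence of that
variable. Any other window equals one that touches an end of $T$.\qed
\end{proof}

For powers of two $\sigma\le R$, where $\sigma<1$ is allowed, let $V(R,\sigma)$
be the set of multiples of $\max(1,\sigma)$ within distance $7R$ of an anchor.
We call these $O(nR/\sigma)$ positions \emph{sites}. By
Lemma~\ref{lem:anchors}, each position $p$ has a site $u$ and an \emph{offset}
$0\le o\le\sigma$ such that $e_{5R}(p,u+o)=0$ and $u+o$ is within $5R$ of an
anchor.

\begin{problem}[$q$-gram distances on SLP]\label{prob}
Preprocess an SLP for $T$ so that, given any $q$ and the positions of two
length-$q$ substrings $S,S'$ of $T$, we can return a number between $\ed(S,S')$
and $\alpha\cdot\ed(S,S')$. We call $\alpha$ the factor.
\end{problem}

This includes the comparison of two compressed strings $S,S'$ with
$|S|\le|S'|$. Let $T=SS'$, and let $S''$ be the length-$|S|$ prefix of $S'$.
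Then $|S'|-|S|+\ed(S,S'')$ lies between $\ed(S,S')$ and $3\,\ed(S,S')$.

An \emph{$\alpha$-estimator} for radius $R$ takes $p,p'$ and returns w.h.p.\ a
number $\tilde e_R(p,p')$ between $e_R(p,p')$ and $\alpha\,e_{4R}(p,p')$.

\begin{lemma}\label{lem:cover}
Given $\alpha$-estimators for all powers of two $4\le R\le N$, a query of
Problem~\ref{prob} can be answered with factor $O(\alpha L)$, using $O(L)$
calls and $O(L)$ further time.
\end{lemma}
\begin{proof}
For $0\le i<q$, let $d(i)=\min(i,q-1-i)$. If $d(i)<20$, compare the characters
of $S$ and $S'$ at offset $i$. Otherwise, take the largest power of two $R$
with $5R\le d(i)$, and select the interval $[2Rj:2Rj+2R)$ that contains $i$.
Since $d(i)<10R$, only $O(1)$ intervals are selected for each $R$. Return the
number of mismatches found plus the estimates for the selected intervals. All
offsets are covered, so this is at least $\ed(S,S')$. The concentric interval
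of radius $4R$ lies in $[0:q)$, so each estimate is at most
$\alpha\cdot\ed(S,S')$.\qed
\end{proof}

\section{Lattice Algorithms}\label{sec:lattice}

We recall two results on lattices and derive the subroutines that we need.
All lattices $\Lambda\subset\mathbb{Q}^d$ have full rank $d=O(L)$, and all
numbers have $L^{O(1)}$ bits. We write $\Lambda^*$ for the dual lattice and
$|\cdot|$ for Euclidean length. We write $\|\cdot\|$ for the distance to the
nearest integer, maximized over the coordinates in the case of a vector.
Fix a parameter $2\le\beta\le L$.

\begin{lemma}[\cite{gn,alns,mv,kannan,dh}]\label{lem:cvp}
There are $\gamma=L^{O(L/\beta)}$ and $\tau=2^{O(\beta)}L^{O(1)}$ such that,
given $\Lambda$ and $y$, we can find $v\in\Lambda$ with
$|v-y|\le\gamma\cdot\dist(y,\Lambda)$ in time $\tau$.
\end{lemma}

This combines slide reduction with block size $\beta$~\cite{gn,alns}, an exact
algorithm for the blocks~\cite{mv}, and the reduction from the approximate
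closest vector problem to the approximate shortest vector
problem~\cite{kannan,dh}.

\begin{lemma}[\cite{hastad}]\label{lem:hastad}
For $y\notin\Lambda$, some nonzero $\xi\in\Lambda^*$ satisfies
$\|\langle\xi,y\rangle\|\ge|\xi|\cdot\dist(y,\Lambda)/(6d^2+1)$.
\end{lemma}

We take $\gamma$ to be an integer, and let $\Gamma$ be the least power of two
that is at least $(\gamma L)^{10}$. Below, $\tau$ absorbs factors of
$L^{O(1)}$.

\begin{lemma}\label{lem:sample}
Given $\Lambda$ and $\zeta>0$, we can sample each of the following in time
$\tau$.

(a) A vector $v\in\Lambda$ with $|v|\le8\gamma d^2\zeta$ such that, whenever
$E\subseteq\Lambda$ and $\Pr[v\in E]>5/8$, the set $E-E$ contains all lattice
vectors of length at most $\zeta$.

(b) A vector $\xi\in\Lambda^*$ with $|\xi|\le1/\zeta$ such that
$\Pr[\|\langle\xi,y\rangle\|\ge1/8]\ge3/8$ whenever
$\dist(y,\Lambda)\ge32\gamma d^4\zeta$.
\end{lemma}
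\begin{proof}
(a) Make the algorithm of Lemma~\ref{lem:cvp} commute with translations by
$\Lambda$: reduce the target modulo the basis, and add the subtracted vector
back to the answer. Draw a uniform target in $[0,4d\zeta)^d$ from a grid
$\frac1a\ZZ^d\supseteq\Lambda$ with $a\zeta\in\ZZ$, and let $v$ be the answer.
Its length is at most $1+\gamma$ times that of the target. If $v_0\in\Lambda$
and $|v_0|\le\zeta$, translation by $v_0$ changes the distribution of the
target, and hence of $v$, by at most $1/4$ in total variation. So
$\Pr[v+v_0\in E]>3/8$, and some outcome has both $v$ and $v+v_0$ in $E$.

(b) Apply (a) to $\Lambda^*$ with $\zeta'=1/(8\gamma d^2\zeta)$. An integer
multiple $\xi_0$ of the vector in Lemma~\ref{lem:hastad} has
$\|\langle\xi_0,y\rangle\|\ge1/4$ and
$|\xi_0|\le(6d^2+1)/(2\,\dist(y,\Lambda))\le\zeta'$. For
$E=\{\xi:\|\langle\xi,y\rangle\|<1/8\}$ we have $\xi_0\notin E-E$, so $E$ has
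probability at most $5/8$.\qed
\end{proof}

Let $Q=2^{10L}$ and $P=Q^2$. We identify an element of $\ZZ_P$ with its
representative in $(-P/2,P/2]$. A \emph{character} is a multiple of $1/P$,
taken modulo $1$. A list of elements of $\ZZ_P$ is \emph{dissociated} if its
subset sums are distinct. Such a list has at most $\log P$ elements. Every
element of a set is a $\{0,\pm1\}$-combination of any maximal dissociated
subset.

\begin{lemma}\label{lem:bohr}
Let $\theta_1,\ldots,\theta_m$ be characters, and let $\rho_1,\ldots,\rho_m>0$.

(a) Given $b_1,\ldots,b_m$, in time $m\tau$ we can either find $s\in\ZZ_P$ with
$\|\theta_is-b_i\|\le\Gamma\rho_i$ for all $i$, or correctly report that no $s$
has $\|\theta_is-b_i\|\le\rho_i$ for all $i$.

(b) If $m=O(L)$, in time $\tau$ we can find a set $Z$ of $O(L)$ elements, each
with $\|\theta_iz\|\le\Gamma\rho_i$ for all $i$, such that w.h.p.\ every $s$
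with $\|\theta_is\|\le\rho_i$ for all $i$ is a sum of at most $\Gamma$ elements
of $\pm Z$.
\end{lemma}
\begin{proof}
For a set $I$ of indices, consider the lattice of dimension $d=|I|+1$ given by
\begin{equation}\label{eq:bohr}
 \Lambda_I=\big\{\big(s/P,\ ((\theta_is-z_i)/\rho_i)_{i\in I}\big)
 : s,z_i\in\ZZ\big\}.
\end{equation}

(a) Start with $I=\emptyset$, and apply Lemma~\ref{lem:cvp} to the target
$(0,(b_i/\rho_i)_{i\in I})$. If a solution $s^*$ exists, the answer is within
$\gamma d$ of the target, so otherwise we report that there is none. Return the
resulting $s$ if it meets all constraints within $\Gamma\rho_i$. If it does
not, add a violated index to $I$ and repeat. Report that there is no solution
once $|I|>\log P$.

To justify the last report, suppose that $s^*$ exists. Number the indices in
order of insertion, and let $s_j$ be the answer that violated index $j$. Then
$\|\theta_j(s_j-s^*)\|>(\Gamma-1)\rho_j$, while
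$\|\theta_j(s_{j'}-s^*)\|=O(\gamma L)\rho_j$ for $j'>j$. Looking at the least
index in a $\{0,\pm1\}$-relation shows that the elements $s_j-s^*$ are
dissociated. So there are at most $\log P$ of them.

(b) Let $I$ contain all indices. Draw $O(L)$ samples by
Lemma~\ref{lem:sample}(a) with $\zeta=d$, and let $Z$ consist of their values
of $s$ modulo $P$. Let $S$ be the set of subset sums of the values drawn so
far. A value outside $S-S$ doubles $|S|$, which can happen at most $\log P$
times. Thus w.h.p.\ we reach a point at which a fresh value lies in $S-S$ with
probability above $5/8$. Every $s$ in the statement comes from a vector of
length at most $d$, and so lies in $(S-S)-(S-S)$.\qed
\end{proof}

For a list $A$ of elements of $\ZZ_P$ with positive weights $w(a)$, let $|s|_A$
be the least weight $\sum_a|z_a|w(a)$ of a representation $s=\sum_az_aa$ with
integer coefficients.

\begin{lemma}\label{lem:char}
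In time $(|A|+1)\tau$ we can sample a character $\theta$ such that
$\|\theta s\|\le|s|_A$ for all $s$. Moreover, for each $s$, either
$\Pr[\|\theta s\|\ge1/8]\ge3/8$, or $s$ has a representation of weight at most
$\Gamma$ with at most $\log P$ nonzero coefficients.
\end{lemma}
\begin{proof}
Let $d=\log P+1$. For $A'\subseteq A$, let $\Lambda$ consist of the vectors
$(2\Gamma z_0,(w(a)z_a)_{a\in A'})$ with integer coefficients such that
$z_0+\sum z_aa\equiv0\pmod P$. Let $y(s)=(2\Gamma s,0,\ldots,0)$. Then
$\dist(y(s),\Lambda)$ is the least length of a vector of the same form with
$z_0+\sum z_aa\equiv s$. It does not increase when $A'$ grows.

Start with $A'=\emptyset$, and scan $A$ by nondecreasing weight. Add $a$ to
$A'$ unless Lemma~\ref{lem:cvp} finds a lattice vector within $\gamma d\,w(a)$
of $y(a)$. A $\{0,\pm1\}$-combination of earlier elements of $A'$ is never
added. So $A'$ is dissociated, and the dimension stays at most $d$. At the end,
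$\dist(y(a),\Lambda)\le\gamma d\,w(a)$ for all $a\in A$.

Sample $\xi$ by Lemma~\ref{lem:sample}(b) with $\zeta=\gamma d$, and let
$\theta=\langle\xi,y(1)\rangle$. This is a character because $y(P)\in\Lambda$,
and $\|\theta a\|\le w(a)$ for all $a\in A$. If the probability bound fails for
$s$, then $\dist(y(s),\Lambda)<32\gamma^2d^5$. The corresponding vector has
$\ell_1$-norm at most $\Gamma$, which forces $z_0=0$ and gives the
representation.\qed
\end{proof}

We call a vector $\Theta$ of $O(L)$ independent samples from
Lemma~\ref{lem:char} a \emph{separating family} for $A$. By a union bound,
w.h.p.\ all $s\in\ZZ_P$ satisfy
\begin{equation}\label{eq:sep}
 \|\Theta s\|\le|s|_A,\qquad\mbox{and}\qquad
 \|\Theta s\|<1/8\ \Longrightarrow\ |s|_A\le\Gamma .
\end{equation}

\section{$O(n^2N^\epsilon)$ Algorithm}\label{sec:main}

Fix a constant $0<\epsilon\le1/2$, and let $\beta=\lceil\epsilon L\rceil$. Then
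$\tau=N^{O(\epsilon)}$ and $\Gamma=L^{O(1/\epsilon)}$. Let
\[
 K=\Gamma^{7+\lceil1/\epsilon\rceil},\qquad
 C=\Gamma^7K=L^{O(1/\epsilon^2)} .
\]
We first solve a search problem on $\ZZ_P$ that does not mention strings. We
then use it to pass from radius $R$ to radius $N^{\epsilon}R$ with a loss of
$C^{O(1)}$.

\subsection{Shift Trees}

\begin{definition}
A shift tree is a complete binary tree with $M$ leaves, $2\le M\le N$. Each
leaf $v$ has a character $\theta_v$ and a weight $w_v>0$ with
$w_v\|\theta_v\|\le1$. For $s\in\ZZ_P$, let $g_v(s)=w_v\|\theta_vs\|$ if $v$ is
a leaf, and
\[
 g_v(s)=\min_{\delta\in\ZZ}
 \big(|\delta|+g_{v_1}(s+\delta)+g_{v_2}(s+\delta)\big)
\]
if $v$ has children $v_1,v_2$. We write $g$ for the function at the root.
\end{definition}

Each $g_v$ is a \emph{seminorm}: it is nonnegative, symmetric, subadditive, and
zero at $0$. Also $g_v(1)\le1$. Given a power of two $k$, possibly below $1$,
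we wish to describe all $s$ with $g(s)\le k$.

We compute a \emph{table} for each node $v$. It consists of a vector $\Theta_v$
of $O(L)$ characters, a precision $\rho_v$, and a list of \emph{entries}
$(b,f)$, one of which is $(0,0)$. We call $f$ the \emph{value} of the entry.
An element $s$ \emph{matches} the entry \emph{within} $\lambda$ if
$\|\Theta_vs-b\|\le\lambda\rho_v$. For a leaf, $\Theta_v=(\theta_v)$ and
$\rho_v=k/(Mw_v)$, and the entries are $(j\rho_v,|j|k/M)$ for the integers
$|j|\le2M$.

\subsection{Tables Over a Shift Tree}\label{sec:tables}

The remaining tables are computed level by level, from the bottom. We maintain
one global set of characters, called \emph{cuts}, which is initially empty.
The cuts discard elements of $\ZZ_P$, and this keeps the tables small.

A \emph{threshold} is one of the $\Gamma M$ multiples of $k/M$ in
$(0,\Gamma k]$. An \emph{allowed shift} is a multiple of $\max(1,k/M^2)$ in
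$[-k,k]$. Let $\rho=1/(K\Gamma^7)$ and $W=M\Gamma^{15}P^{15\epsilon}$.
Each step below is completed for all nodes $v$ of the current level before the
next step begins.

\begin{enumerate}
\item \emph{Candidates.}
For each entry $(b_1,f_1)$ of $v_1$, each entry $(b_2,f_2)$ of $v_2$, and each
allowed shift $\delta$, apply Lemma~\ref{lem:bohr}(a) to the following
constraints on $x$: the element $x+\delta$ matches both entries within $1$, and
$\|\chi x\|\le\Gamma^{-2}$ for all cuts $\chi$. A returned $x$ is a
\emph{candidate} of value $|\delta|+f_1+f_2$.

Let $Z_v$ be the set given by Lemma~\ref{lem:bohr}(b) for the constraints
$\|\Theta_{v_i}z\|\le2\Gamma\rho_{v_i}$, $i=1,2$. Let $U_v(t)$ consist of $Z_v$
and the candidates of value at most $t$.

\item \emph{Cuts.}
Repeat the following $O(L)$ times. Draw a uniform threshold $t$. Apply
Lemma~\ref{lem:char} to the elements of $U_v(t)$, each with weight
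$\Gamma^{-4}$, and the element $1$ with weight $\Gamma^{-4}/k$. Add the result
to the cuts.

\item \emph{New candidates.}
Compute the candidates again, using the enlarged set of cuts. The sets $Z_v$
and $U_v(t)$ are not changed.

\item \emph{Merging.}
Try the thresholds $t$ in increasing order. Draw a separating family $\Theta$
for the elements of $U_v(t)$, each with weight $1/K$, and the element $1$ with
weight $M/(Kk)$. Start with the list of new candidates, and perform $\Gamma$
rounds of the following.
\begin{itemize}
\item Replace each $x$ by all $x+z$ with $z\in\pm Z_v\cup\{0\}$, each with the
value of $x$.
\item Scan the list by nondecreasing value, and keep $x$ only if
$\|\Theta(x-x')\|>\rho/\Gamma$ for all $x'$ kept earlier in this scan.
\end{itemize}
Let $t_v$ be the first threshold for which no round keeps more than $W$
elements, and abort if there is none. For this threshold, set $\Theta_v=\Theta$
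and $\rho_v=\rho$. The entries are $(0,0)$ and the pairs $(\Theta x,f)$, where
$x$ is in the final list and $f$ is its value.
\end{enumerate}

Every table has $O(W)$ entries, so the total time is $(MN^\epsilon)^{O(1)}$.
We first show that small thresholds suffice in Step~4.

\begin{lemma}\label{lem:size}
W.h.p.\ the algorithm does not abort, and $\sum_vt_v\le\Gamma^2k$ on each
level.
\end{lemma}
\begin{proof}
Fix the outcome of Step~1. For $s\in\ZZ_P$, let $t_v(s)$ be the least threshold
$t$ such that $s=y+\delta$, where $y$ is a sum of at most $\Gamma^5$ elements
of $\pm U_v(t)$ and $|\delta|\le\Gamma^5k$. Let $t_v(s)=\infty$ if there is
none. Let $\nu_v(s)$ be the number of thresholds below $t_v(s)$.

By Lemma~\ref{lem:char}, a cut $\chi$ drawn at $v$ has $\|\chi s\|\ge1/8$ with
probability at least $\frac38\nu_v(s)/(\Gamma M)$. If
$\sum_v\nu_v(s)\ge\Gamma M$, then one repetition over all $v$ produces such a
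cut with probability at least $1-e^{-3/8}$. Let $\Omega$ be the set of $s$ with
$\|\chi s\|<1/8$ for all cuts after Step~2. By a union bound, w.h.p.\ every
$s\in\Omega$ has $\sum_v\nu_v(s)<\Gamma M$. Then all $t_v(s)$ are finite, and
$\sum_vt_v(s)\le2\Gamma k$.

Take a maximal dissociated subset of $\Omega$. Let $\bar t_v$ be the largest
$t_v(s)$ over this subset, or $k/M$ if it is empty. Then
$\sum_v\bar t_v\le2\Gamma k\log P\le\Gamma^2k$. It remains to show that no
round keeps more than $W$ elements when $t=\bar t_v$.

All new candidates lie in $\Omega$, so they are $\{0,\pm1\}$-combinations of
the subset. Thus every list element has the form $y+\delta$, where $y$ is a sum
of at most $\Gamma^6$ elements of $\pm U_v(\bar t_v)$ and
$|\delta|\le\Gamma^6k$. By~(\ref{eq:sep}), $\|\Theta y\|\le\Gamma^6/K$. Let
$\hat y$ be the real vector congruent to $\Theta y$ with
$|\hat y|_\infty\le\Gamma^6/K$.

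These vectors span a space of small dimension $d$. Indeed, let
$\hat y_1,\ldots,\hat y_d$ be linearly independent, so that $d=O(L)$. Their
combinations with integer coefficients in $[0,K/\Gamma^7)$ are distinct and
have $\ell_\infty$-norm at most $d/\Gamma<1/2$. They are therefore distinct
modulo $1$, and the same combinations of $y_1,\ldots,y_d$ are distinct in
$\ZZ_P$. Hence $(K/\Gamma^7)^d\le P$, which gives $\Gamma^d\le P^\epsilon$.

Split the range of $\delta$ into at most $M\Gamma^{15}$ intervals of length
$k/(2M\Gamma^8)$. Within one interval,
$\|\Theta(\delta-\delta')\|\le\rho/(2\Gamma)$. So the kept elements with
$\delta$ in one interval have vectors $\hat y$ at pairwise
$\ell_\infty$-distance more than $\rho/(2\Gamma)=1/(2K\Gamma^8)$. By comparing
volumes in the $d$-dimensional space, there are at most
$(1+4\Gamma^{14})^d\le P^{15\epsilon}$ of them.\qed
\end{proof}

Next we show that values are lower bounds along any fixed good solution.

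\begin{lemma}\label{lem:complete}
Fix $s$ with $g(s)\le k$. With probability at least $1/2$, $s$ matches within
$1$ an entry of the root whose value is at most $2k$.
\end{lemma}
\begin{proof}
Take optimal shifts for $s$, and round each towards zero to an allowed shift
$\delta_v$. The argument of each leaf moves by at most $(k/M^2)\log M$, so the
total cost is now at most $2k$. Let $s_v$ be $s$ plus the shifts of the proper
ancestors of $v$, and let $k_v$ be the cost incurred in the subtree of $v$.
Then $|s_u-s_v|\le2k$ for all $u,v$, and $\sum_vk_v\le2k$ on each level.

A threshold drawn at $v$ in Step~2 is below $k_v$ with probability at most
$k_v/(\Gamma k)$. So with probability $1-O(L^2/\Gamma)\ge3/4$, this never
happens. Assume so, and assume that all calls to Lemma~\ref{lem:bohr}(b)
succeed. We prove two claims by induction on the level: each $s_v$ matches
within $1$ an entry of $v$ of value at most $k_v$, and
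$\|\chi s_u\|\le\Gamma^{-2}$ for all cuts $\chi$ and all nodes $u$.

By induction, $s_v$ satisfies the constraints of Step~1 for $\delta_v$ and
suitable entries of the children. So there is a candidate $x$ of value at most
$k_v$ with $\|\Theta_{v_i}(s_v-x)\|\le(\Gamma+1)\rho_{v_i}$ for $i=1,2$. Hence
\begin{equation}\label{eq:sum}
 s_v=x+z_1+\cdots+z_\Gamma\qquad\mbox{with } z_j\in\pm Z_v\cup\{0\}.
\end{equation}
For a cut $\chi$ drawn at $v$ we have $x\in U_v(t)$, and so
$\|\chi s_u\|\le(\Gamma+3)\Gamma^{-4}\le\Gamma^{-2}$ for all $u$. This is the
second claim. It follows that~(\ref{eq:sum}) also holds for a new candidate $x$
of value at most $k_v$. After $j$ rounds of Step~4, the list contains some
$x_j$ of value at most $k_v$ with
$\|\Theta(x_j-x-z_1-\cdots-z_j)\|\le j\rho/\Gamma$. Taking $j=\Gamma$ gives the
first claim.\qed
\end{proof}

It remains to bound the error caused by merging. Two merged elements can differ
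considerably under $g_v$. However, a sum of very many such differences obeys
the same bound as a single one. We can therefore charge each difference a small
price, and pay the remainder only once per node.

\begin{lemma}\label{lem:sound}
W.h.p.\ every $s$ that matches an entry $(b,f)$ of the root within $\Gamma^4$
satisfies $g(s)\le f+2\Gamma^6Kk$.
\end{lemma}
\begin{proof}
For the analysis only, we define seminorms $g'_v$ and numbers $E_v,F_v$ such
that
\begin{itemize}
\item[(i)] $g'_v(s)\le f+E_v$ if $s$ matches an entry $(b,f)$ of $v$ within
$\Gamma^4$, and
\item[(ii)] $g_v(s)\le g'_v(s)+F_v$ for all $s$.
\end{itemize}
For a leaf, take $g'_v=g_v$, $E_v=\Gamma^4k/M$ and $F_v=0$. For an internal
node, let
\[
 h_v(s)=\min_{\delta\in\ZZ}
 \big(|\delta|+g'_{v_1}(s+\delta)+g'_{v_2}(s+\delta)\big),
 \qquad \pi_v=t_v+E_{v_1}+E_{v_2}.
\]
Then $h_v$ is a seminorm, $h_v(1)\le1$, and $g_v\le h_v+F_{v_1}+F_{v_2}$.

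Let $x$ be a candidate of value $f$ from Step~1 or~3, plus at most $\Gamma$
elements of $\pm Z_v$. If $\delta$ is the shift of the candidate, then
$x+\delta$ matches its two entries within $\Gamma+2\Gamma^3\le\Gamma^4$.
So by~(i),
\begin{equation}\label{eq:cand}
 h_v(x)\le f+E_{v_1}+E_{v_2}.
\end{equation}
The elements of $Z_v$ match the zero entries of both children within
$2\Gamma^2$. Thus $h_v\le\pi_v$ on all of $U_v(t_v)$. Since also
$\pi_v\ge k/M$, property~(\ref{eq:sep}) gives
\begin{equation}\label{eq:flat}
 \|\Theta_vs\|<1/8\ \Longrightarrow\ h_v(s)\le\Gamma K\pi_v .
\end{equation}

Call $z$ \emph{fine} if $\|\Theta_vz\|\le\Gamma^4\rho=1/(K\Gamma^3)$. The
bound~(\ref{eq:flat}) applies to any sum of at most $K\Gamma^2$ fine elements.
Splitting a longer sum into such groups, we get
\begin{equation}\label{eq:growth}
 h_v(z_1+\cdots+z_j)\le j\pi_v/\Gamma+\Gamma K\pi_v
 \qquad\mbox{for all fine } z_1,\ldots,z_j .
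\end{equation}
Define the seminorm
\[
 g'_v(s)=\min\{\,h_v(s-z_1-\cdots-z_j)+j\pi_v/\Gamma :
 j\ge0,\ z_1,\ldots,z_j\mbox{ fine}\,\}.
\]
By~(\ref{eq:cand}), (i) holds with $E_v=E_{v_1}+E_{v_2}+\pi_v/\Gamma$.
By~(\ref{eq:growth}), (ii) holds with $F_v=F_{v_1}+F_{v_2}+\Gamma K\pi_v$.
Note that $F_v$ does not enter the definition of any $\pi_u$.

Let $E^{(i)}$ be the sum of $E_v$ over the nodes at height $i$. Then
$E^{(0)}=\Gamma^4k$, and Lemma~\ref{lem:size} gives
$E^{(i)}\le(1+1/\Gamma)E^{(i-1)}+\Gamma k$. The height is at most $L$, so
$E^{(i)}\le2\Gamma^4k$ for all $i$. Hence $\sum_v\pi_v\le3\Gamma^4k$ on each
level, and the root has $F_v\le3L\Gamma^5Kk\le\Gamma^6Kk$. The lemma follows
from (i) and~(ii).\qed
\end{proof}

An \emph{affine combination} of integers $x_i$ is a sum $\sum z_ix_i$ with
$z_i\in\ZZ$ and $\sum z_i=1$. Its \emph{size} is $\sum|z_i|$.

\begin{lemma}\label{lem:search}
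Given a shift tree, $k$, and $0<\Delta\le N$, in time $(MN^\epsilon)^{O(1)}$ we
can compute a set $\XX$ of integers such that w.h.p.\ the following hold.

(a) Every $x\in\XX$ has $|x|\le C\Delta$ and $g(Q+x)\le Ck$.

(b) Every integer $x^*$ with $|x^*|\le\Delta$ and $g(Q+x^*)\le k$ is an affine
combination of $\XX$ of size at most $C$.
\end{lemma}
\begin{proof}
Compute the tables, and let $\Theta$ belong to the root. A bound on $|x|$ is a
constraint on the character $1/P$. For each root entry of value at most $2k$,
apply Lemma~\ref{lem:bohr}(a) to the constraints that $|x|\le\Delta$ and that
$Q+x$ matches the entry within $1$. Let $Z$ be given by
Lemma~\ref{lem:bohr}(b) for $|z|\le2\Gamma\Delta$ and
$\|\Theta z\|\le2\Gamma\rho$. Output each $x$ found, and each $x+z$ with
$z\in Z$. All outputs meet their constraints within a factor of
$\Gamma+2\Gamma^2$, so Lemma~\ref{lem:sound} gives~(a).

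By Lemma~\ref{lem:complete}, $Q+x^*$ matches one of these entries within $1$
with probability at least $1/2$. Let $x$ be found for that entry. Then $x^*-x$
is a sum of at most $\Gamma$ terms $\pm((x+z)-x)$. This holds over the
integers, because all terms are much smaller than $P$. The union of $O(L)$
independent runs satisfies (b) for all $x^*$.\qed
\end{proof}

\subsection{From Shift Trees to Edit Distances}

Let $\omega=2^{-3L}$. In this subsection, radii are powers of two between $4$
and $N$.

\begin{definition}
An $(R,\alpha)$-catalog stores, for each ordered pair $u,v\in V(R,R/32)$, a
list of integers $x$ with $|x|\le R/8$ and weights $w(x)\ge\omega/C$, such that
the following hold.
\begin{itemize}
\item[(A1)] Every listed $x$ has $e_{2R}(u,v+x)\le\alpha\,w(x)$.
\item[(A2)] Every integer $x$ with $|x|\le R/16$ is an affine combination
$\sum z_ix_i$ of the list with $\sum|z_i|w(x_i)\le e_{3R}(u,v+x)+\omega$.
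\end{itemize}
We require $\alpha\ge2$, and that each list has $N^{O(\epsilon)}$ elements.
\end{definition}

A catalog lets us express the distance of two blocks, as a function of their
relative shift, by leaves of a shift tree. The large number $Q$ serves to count
the coefficients of a combination.

\begin{lemma}\label{lem:leaves}
Given an $(R,\alpha)$-catalog and positions $p,p'$, in $N^{O(\epsilon)}$ time
we can compute a function $\psi(y)=\sum_{j=1}^mw_j\|\theta_j(Q+y)\|$ with
$w_j\|\theta_j\|\le1$ for all $j$, where $m=\Theta(L^2)$ is a fixed power of
two. W.h.p., for all integers $|y|\le R/32$,
\[
 e_R(p,p'+y)\le16\Gamma\alpha\,\psi(y),\qquad
 \psi(y)\le m\,(e_{4R}(p,p'+y)+\omega).
\]
\end{lemma}
\begin{proof}
Let $u,v$ be the sites of $p,p'$, with offsets $o,o'$, and put
$\bar x=o'-o+y$. Then $|\bar x|\le R/16$, and~(\ref{eq:basic}) gives
\[
 e_R(p,p'+y)\le e_{3R/2}(u,v+\bar x)\le e_{3R}(u,v+\bar x)\le e_{4R}(p,p'+y).
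\]
Let $A$ contain $Q+x_i-(o'-o)$ with weight $w(x_i)$ for each $x_i$ listed for
$u,v$, and the element $1$ with weight $1$. For each power of two $t$ in
$[2^{-5L},2^{2L}]$, draw a separating family for $A$ with all weights divided
by $t$. Each of its characters $\theta$ contributes the term
$t\|\theta(Q+y)\|$. Repeat terms if necessary to get exactly $m$. We have
$t\|\theta s\|\le|s|_A$ for all $s$. Taking $s=1$ gives $w_j\|\theta_j\|\le1$,
and taking $s=Q+y$ gives the second inequality by~(A2).

For the first inequality we may assume $8\psi(y)<2^{2L}$, since $e_R\le2N$.
Let $t$ be the least of our powers of two above $8\psi(y)$. By~(\ref{eq:sep}),
$|Q+y|_A\le\Gamma t$. All weights exceed $2^{-4L}$ and $Q+y\ne0$, so
$t\ne2^{-5L}$, and hence $t\le16\psi(y)$. A representation of weight at most
$\Gamma t$ has at most $2^{7L}$ summands. As $Q=2^{10L}$ and $P=Q^2$, it must
satisfy $\sum z_i=1$ and $\bar x=z_0+\sum z_ix_i$ over the integers, where
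$z_0$ is the coefficient of $1$.

So $\bar x$ is reached from one listed integer by steps of the form $x_i-x_j$
or $\pm1$, each of length at most $R/4$. Order the steps so that each moves
towards $\bar x$ whenever the current value $a$ differs from $\bar x$. This is
possible because the remaining steps sum to $\bar x-a$. Then always
$|a-\bar x|\le R/4$, and so $|a-x_j|\le R/2$. By~(\ref{eq:basic}) and~(A1),
\[
 e_{3R/2}(v+a,v+a+x_i-x_j)\le e_{2R}(v+x_j,v+x_i)\le\alpha(w(x_i)+w(x_j)).
\]
A step $\pm1$ costs at most $2\le\alpha$. Using (A1) for the starting value and
summing, we get
$e_{3R/2}(u,v+\bar x)\le\alpha\Gamma t\le16\Gamma\alpha\,\psi(y)$.\qed
\end{proof}

From now on, $\alpha$ is polylogarithmic in $N$.

\begin{corollary}\label{cor:est}
An $(R,\alpha)$-catalog gives a $\Gamma^2\alpha$-estimator for radius $R$ with
$N^{O(\epsilon)}$ query time.
\end{corollary}
\begin{proof}
Return $\lfloor16\Gamma\alpha\,\psi(0)\rfloor$. Distances are integers, and the
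rounding removes the term $\omega$ when $e_{4R}(p,p')=0$.\qed
\end{proof}

\begin{lemma}\label{lem:step}
Let $R'=BR$ with $4\le B\le2^{\lceil\epsilon L\rceil}$. From an
$(R,\alpha)$-catalog we can compute w.h.p.\ an $(R',2C^3\alpha)$-catalog in
$n^2N^{O(\epsilon)}$ time.
\end{lemma}
\begin{proof}
Fix sites $u,v$ for radius $R'$, and let $\kappa$ be one of
$2^{-L},1,2,4,\ldots,8R'$. We compute a set $\XX_\kappa$ of integers in
$[-R'/8,R'/8]$ such that
\begin{itemize}
\item[(i)] every $x\in\XX_\kappa$ has $e_{2R'}(u,v+x)\le\alpha C^2\kappa$, and
\item[(ii)] every $x$ with $|x|\le R'/16$ and $e_{3R'}(u,v+x)\le\kappa$ is an
affine combination of $\XX_\kappa$ of size at most $C$.
\end{itemize}
This suffices. For $\kappa\ge1$, give the elements of $\XX_\kappa$ the weight
$\kappa/(2C)$. For $\kappa=2^{-L}$, the distances in (i) are below $1$, hence
zero, and we use the weight $\omega/C$. Then (A1) follows from (i), and (A2)
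follows from (ii) for the least $\kappa\ge e_{3R'}(u,v+x)$.

Let $\Delta=R/(64C)$ and $k=\Gamma\kappa$.

\smallskip\noindent\emph{Case $k\le\Delta$.}
Consider each of the $O(BC)$ multiples $x_0$ of $\max(1,\Delta)$ with
$|x_0|\le R'/16$. Let $\psi_i$ be given by Lemma~\ref{lem:leaves} for the
positions $u+c_i$ and $v+x_0+c_i$. Form the shift tree whose $M=2Bm$ leaves are
the terms of $\psi_1,\ldots,\psi_{2B}$ in order, so that each block has its own
subtree. Apply Lemma~\ref{lem:search}, and put $x_0+x$ in $\XX_\kappa$ for each
output $x$.

For (i), take shifts that attain $g(Q+x)\le Ck$. Let $y_i$ be their sum from
the root down to, and including, the top node of block $i$. Each shift affects
a consecutive range of blocks, so $\var(y)\le2Ck$. Dropping the shifts further
down changes each leaf cost by at most their total length within its block, so
$\sum_i\psi_i(x+y_i)\le mCk$. Also $|x+y_i|\le C\Delta+Ck\le R/32$.
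Lemmas~\ref{lem:blocks}(a) and~\ref{lem:leaves} give
\[
 e_{2R'}(u,v+x_0+x)\le4Ck+16\Gamma\alpha mCk\le\alpha C^2\kappa .
\]

For (ii), write the given integer as $x_0+x$ with $|x|\le\Delta$, and take $y$
from Lemma~\ref{lem:blocks}(b). Then $|x+y_i|\le\Delta+\kappa\le R/32$. Choose
the shifts so that their sum down to any internal node is $y_i$, where $i$ is
the block of its leftmost leaf. The shifts of one level cost at most $\var(y)$.
Hence $g(Q+x)\le\kappa\log M+m(8\kappa+2B\omega)\le k$, and
Lemma~\ref{lem:search}(b) applies.

\smallskip\noindent\emph{Case $k>\Delta$.}
Here $\kappa\ge1$, and there are only $O(BC\Gamma)$ multiples $x_0$ of $\kappa$
with $|x_0|\le R'/16$. For each, use Corollary~\ref{cor:est} and dynamic
programming to minimize
\[
 2\var(y)+\textstyle\sum_i\tilde e_R(u+c_i,\,v+x_0+c_i+y_i),
\]
where each $y_i$ ranges over the $O(B)$ multiples of $\max(1,\kappa/B)$ in
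$[-3\kappa,3\kappa]$. If the minimum is at most $42\Gamma^2\alpha\kappa$, put
$x_0$ in $\XX_\kappa$, together with all $x_0+2^j$ for
$1\le2^j\le\min(\kappa,R'/16)$. Then (i) follows from
Lemma~\ref{lem:blocks}(a) and~(\ref{eq:basic}).

For (ii), round $x$ towards zero to a multiple $x_0$ of $\kappa$. Then
$e_{3R'}(u,v+x_0)\le3\kappa$. Take $y$ from Lemma~\ref{lem:blocks}(b), and
round it towards zero to the permitted values. This adds at most $4\kappa$ to
$\var(y)$ and to the sum of the distances $e_{4R}$. So the minimum is at most
$14\kappa+28\Gamma^2\alpha\kappa$, and $x_0$ is accepted. The binary expansion
of $|x-x_0|$ gives an affine combination of size $O(L)$.

\smallskip
Each of the $O(n^2)$ pairs takes $N^{O(\epsilon)}$ time. The bound on the
length of the new lists depends only on $B$ and $N$, and not on the old
lists.\qed
\end{proof}

We can now state the first result.

\begin{theorem}\label{thm:polylog}
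For every constant $0<\epsilon<1$, Problem~\ref{prob} can be solved with factor
$(\log N)^{O(1/\epsilon^3)}$, with $O(n^2N^\epsilon)$ preprocessing time and
$O(N^\epsilon)$ query time. Each answer is correct with high probability. In
particular, the edit distance of two strings of total length $N$, given by SLPs
of total size $n$, can be approximated within this factor in $O(n^2N^\epsilon)$
time.
\end{theorem}
\begin{proof}
For $R\in\{4,8\}$, listing only $0$, with weight $e_{2R}(u,v)+\omega$, gives an
$(R,2)$-catalog. For every larger radius $R'$, apply Lemma~\ref{lem:step} with
$R=\max(4,R'/2^{\lceil\epsilon L\rceil})$. Each radius is reached in
$O(1/\epsilon)$ steps, so $\alpha=C^{O(1/\epsilon)}=L^{O(1/\epsilon^3)}$. Apply
Corollary~\ref{cor:est} and Lemma~\ref{lem:cover}, and divide $\epsilon$ by a
suitable absolute constant.\qed
\end{proof}

\section{$nN^{o(1)}$ Algorithm}\label{sec:linear}

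The factor $n^2$ comes from treating all pairs of sites. We now replace the
catalog by a sparse graph that is found by hashing, at the price of a larger
approximation factor. Let $L^{2/3}(\log L)^{1/3}\le\beta\le L$, and take
$\Gamma$ and $\tau$ for this $\beta$. Let
\[
 B=2^{\lceil L\sqrt{(\log L)/\beta}\,\rceil},\qquad H=B\Gamma^7,\qquad
 \Delta_R=R/H^2,\qquad \sigma_R=R/H^3 .
\]
Then $H=B^{O(1)}=N^{o(1)}$, and all factors $\alpha$ below are $N^{o(1)}$.
Radii and thresholds $k$ are powers of two.

\subsection{Window Neighbor Graph and Probes}

\begin{definition}
An $(R,\alpha)$-graph has the vertex set $V(R,\sigma_R)$. An edge $(u,v,x,w)$
from $u$ to $v$ has an integer gain $x$ with $|x|\le4\Delta_R$, and a weight
$w\ge0$. It may be traversed backwards, with gain $-x$. The gain of a walk is
the sum of its gains. We require the following.
\begin{itemize}
\item[(G1)] Every edge has $e_{2R}(u,v+x)\le\alpha w$.
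\item[(G2)] For all sites $u,v$ and integers $|x|\le\sigma_R$, some walk from
$u$ to $v$ has gain $x$ and at most $2\Gamma$ edges, each of weight at most
$2e_{3R}(u,v+x)$.
\end{itemize}
\end{definition}

Suppose that each position $p$ is given two characters, a \emph{slope}
$\theta(p)$ and a \emph{phase} $\phi(p)$. Let the \emph{discrepancy}
$D(p,p',x)$ be $1$ if $\theta(p)\ne\theta(p')$, and
$\|\phi(p')+x\theta(p')-\phi(p)\|$ otherwise. It satisfies
$D(p',p,-x)=D(p,p',x)$ and $D(p,p'',x+x')\le D(p,p',x)+D(p',p'',x')$. It is
also subadditive when two assignments are added or subtracted pointwise.

\begin{definition}
An $(R,k,\alpha)$-probe is a random assignment of slopes and phases such that
the following hold for all integers $p,p',y$ and $|x|\le\Delta_R$.
\begin{itemize}
\item[(P1)] $\Ex[D(p,p',x)]\le(e_{4R}(p,p'+x+y)+|y|/H)/k+1/H$.
\item[(P2)] If $e_R(p,p'+x)>\alpha k$, then $\Pr[D(p,p',x)\ge1/8]\ge3/8$.
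\end{itemize}
\end{definition}

\subsection{Constructing the Graphs}

\begin{lemma}\label{lem:toprobe}
Given an $(R,\alpha)$-graph with $nH^{O(1)}$ edges, where $R\ge B$ and
$\alpha\ge2H^3$, and given $k$, we can sample an $(R,k,2\Gamma^4\alpha)$-probe
in $nH^{O(1)}\tau$ time. It can be evaluated at any position in $L^{O(1)}$
time.
\end{lemma}
\begin{proof}
Write $\Delta=\Delta_R$. If $k>\Delta/H$, then $\alpha k>2R$, and the zero
assignment works. Otherwise, add an edge $(u,v,u-v,0)$ for all sites with
$|u-v|\le4\Delta$, and a loop $(v,v,2^j,2^j/H)$ for all $v$ and
$1\le2^j\le\Delta$. These satisfy (G1). Give each edge $e$ the \emph{length}
$\len(e)=(w/k+1/H)/\Gamma^3$.

We decompose the graph as in Bartal~\cite{bartal}. Stage $i=0,1,\ldots$ splits
each part left by the previous stage, starting with the whole graph. It
repeatedly picks a remaining vertex as a center, and removes a ball around it
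in the remaining subgraph. The radius is exponentially distributed with mean
$2^{-i}$. By memorylessness, $e$ is first cut at stage $i$ with probability at
most $2^i\len(e)$. We run $O(L)$ stages, and redraw everything unless all radii
are at most $O(L)$ times their means. This conditioning at most doubles the
probabilities, and the final parts are single vertices.

Call the parts of stage $0$ \emph{clusters}, and their centers \emph{roots}.
From a site $u$, walk to its root through the centers of the parts that contain
$u$. This walk has length $O(L)$. Let $\pi(u)$ be its gain. For an edge
$e=(u,v,x,w)$ inside a cluster, $a_e=\pi(v)+x-\pi(u)$ is the gain of a closed
walk through $e$ and the center of the last part that contains both $u$ and
$v$. The length $\lambda_e$ of this closed walk is $\len(e)+O(L2^{-i})$ if $e$
is first cut at stage $i$, and $\len(e)$ for a loop. Put $\lambda_e=1$ for an
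edge between clusters. Summing over the stages gives
$\Ex[\lambda_e]=O(L^2)\len(e)\le\Gamma\len(e)$.

For each cluster, sample $\theta$ by Lemma~\ref{lem:char} for the elements
$a_e$ with weights $\lambda_e$, and draw a uniform character $\phi_0$. A site
$u$ of the cluster gets the slope $\theta$ and the phase $\phi_0+\pi(u)\theta$.
Write $D'$ for the discrepancy of these values. Every edge has
$D'(u,v,x)\le\lambda_e$. A position with site $u$ and offset $o$ gets the slope
$\theta$ of $u$, and the phase of $u$ plus $o\theta$. If $p,p'$ have sites
$u,v$ and offsets $o,o'$, then $D(p,p',x)=D'(u,v,x')$, where $x'=x+o'-o$.

(P1) is trivial if $|y|>\Delta$. Otherwise, write $v+x'+y=v'+x''$ for a site
$v'$ and $0\le x''\le\sigma_R$. Then $|v'-v|\le4\Delta$, and
$e_{3R}(u,v'+x'')\le\kappa$, where $\kappa=e_{4R}(p,p'+x+y)$. Walk from $u$ to
$v'$ with gain $x''$ by (G2), take the added edge to $v$, and take added loops
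of total gain $-y$. This walk has gain $x'$, at most $3\Gamma$ edges, and
weight at most $4\Gamma\kappa+|y|/H$. Summing
$\Ex[\lambda_e]\le(w/k+1/H)/\Gamma^2$ along it gives (P1).

For (P2), fix the decomposition. If $u$ and $v$ lie in different clusters, the
difference of their phases is uniform, and the bound holds. Otherwise the
discrepancy is $\|\theta a\|$, where $a=\pi(v)+x'-\pi(u)$. Suppose that the
probability bound fails. By Lemma~\ref{lem:char}, $a\equiv\sum z_ea_e$ with
$\sum|z_e|\lambda_e\le\Gamma$ and $O(L)$ nonzero coefficients. Walk from $u$ to
the root. For each nonzero $z_e$, go to the closed walk of $e$, traverse it
$|z_e|$ times in the appropriate direction, and return the same way. Finally
walk to $v$.

The total length is at most $\Gamma+O(L^2)\le2\Gamma$. So the walk has weight
at most $2\Gamma^4k$ and at most $2\Gamma^4H$ edges. All its partial gains have
absolute value at most $8\Gamma^4H\Delta\le R/2$. Its gain is congruent to $x'$
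modulo $P$, and therefore equals $x'$. Translate each instance of (G1) by the
partial gain at the tail of its edge, and use~(\ref{eq:basic}) and the triangle
inequality. This gives
$e_R(p,p'+x)\le e_{3R/2}(u,v+x')\le2\Gamma^4\alpha k$, as required.\qed
\end{proof}

\begin{lemma}\label{lem:tograph}
Let $R'=BR$. Using $BL^{O(1)}$ independent $(R,k,\alpha)$-probes for various
$k$, we can compute w.h.p.\ an $(R',3\Gamma^7\alpha)$-graph with $L^{O(1)}$
edges per site, in $nH^{O(1)}\tau$ time.
\end{lemma}
\begin{proof}
Let $\kappa$ be one of $2^{-L},1,2,4,\ldots,8R'$. Consider triples $(u,v,x)$ of
two sites for radius $R'$ and an integer $|x|\le\Delta_R$. Call a triple
\emph{near} if $|x|\le\sigma_{R'}=\Delta_R/\Gamma^7$ and
$e_{3R'}(u,v+x)\le\kappa$. Call it \emph{far} if
$e_{2R'}(u,v+x)>3\Gamma^7\alpha\kappa$.

For each block $i$ and each $0\le j\le\log(2B)$, draw with probability $2^{-j}$
a probe with threshold $\Gamma^7\kappa/2^j$, and keep it if a fair coin shows
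heads. Assign to a site $u$ the sum of the kept probes, each evaluated at its
position $u+c_i$. For a near triple, Lemma~\ref{lem:blocks}(b) and (P1) bound
the expected discrepancy of the sum by
\[
 \sum_j2^{-j}\Big(\frac{8\kappa+2B\kappa/H}{\Gamma^7\kappa/2^j}
 +\frac{2B}{H}\Big)=O(L/\Gamma^7).
\]

For a far triple, let $f_i=e_R(u+c_i,v+c_i+x)/(\Gamma^7\alpha\kappa)$. Then
$\sum f_i>3$. The sum of $2^{-j}$ over the pairs $(i,j)$ with $f_i>2^{-j}$ is
at least $1$. This is clear if some $f_i>1$. Otherwise, each $f_i>1/(2B)$
contributes at least $f_i/2$, and the other $f_i$ sum to at most $1$. By (P2),
some drawn probe has discrepancy at least $1/8$ with probability at least
$1-e^{-3/8}$. For at least one outcome of its coin, the sum has discrepancy at
least $1/16$. So this happens with probability at least $1/7$.

Take $O(L)$ independent sums. They give each site a slope vector and a phase
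vector $\Phi(u)$. Let $\eta=\Gamma^{-5}$. Call a triple \emph{$\lambda$-good}
if $u$ and $v$ have the same slope vector $\Theta$, and
\[
 |x|\le\lambda\sigma_{R'},\qquad\|\Phi(v)+x\Theta-\Phi(u)\|\le\lambda\eta .
\]
By a union bound, w.h.p.\ no $\Gamma^4$-good triple is far. By Markov's
inequality, a fixed near triple is $1$-good with probability at least $3/4$.

Group the sites by slope vector. For one group, let $\Lambda$ be the
lattice~(\ref{eq:bohr}) for the characters of $\Theta$ with radius $\eta$, and
the character $1/P$ with radius $\sigma_{R'}/P$. Let $d$ be its dimension, and
let $y_u=(0,\Phi(u)/\eta,0)$. If some $(u,v,x)$ is $1$-good, then
$\dist(y_u-y_v,\Lambda)\le d$. Conversely, if this distance is at most
$\Gamma$, then some $(u,v,x)$ is $\Gamma$-good.

Draw $m=O(L)$ vectors $\xi$ by Lemma~\ref{lem:sample}(b) with $\zeta=32md$.
For each, cut $\mathbb{R}/\ZZ$ into eight equal half-open arcs at a random
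rotation. Put two sites of the group in the same \emph{bucket} if their values
$\langle\xi,y_u\rangle$ lie in the same arc for every $\xi$. The sites of a
$1$-good triple are separated with probability at most $8md/\zeta=1/4$.
W.h.p., any two sites in one bucket have
$\dist(y_u-y_v,\Lambda)<32\gamma d^4\zeta\le\Gamma$.

Choose a leader $z$ in each bucket. For each site $u$ in it,
Lemma~\ref{lem:bohr}(a) finds a $\Gamma^2$-good triple $(u,z,x_u)$, which we
add as an edge. Apply Lemma~\ref{lem:bohr}(b) with all radii multiplied by
$3\Gamma^2$, and add loops at $z$ with the resulting gains. All these edges are
$\Gamma^4$-good, and so are not far. Give them the weight $\kappa$, or $0$ if
$\kappa=2^{-L}$, in which case their distances are below $1$. Then (G1) holds.

Suppose that $(u,v,x)$ is $1$-good and that $u,v$ share a bucket. Then
$(z,z,x-x_u+x_v)$ is $3\Gamma^2$-good, so at most $\Gamma$ loops have the total
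gain $x-x_u+x_v$. This holds over the integers, as all gains are much smaller
than $P$. Together with the edges of $u$ and $v$, we obtain a walk of gain $x$
with at most $\Gamma+2$ edges. A fixed near triple gets such a walk with
probability at least $1/2$. Repeating the construction $O(L)$ times for every
$\kappa$ gives (G2).\qed
\end{proof}

Alternating the two lemmas gives the second result.

\begin{theorem}\label{thm:linear}
Let $L=\lceil\log N\rceil$ and $L^{2/3}(\log L)^{1/3}\le\beta\le L$.
Problem~\ref{prob} can be solved with high probability with factor
$2^{O(L\sqrt{(\log L)/\beta})}$, with $n\,2^{O(\beta)}$ preprocessing time and
$L^{O(1)}$ query time. In particular, the edit distance of two strings of total
length $N$, given by SLPs of total size $n$, can be approximated within a
factor of $2^{O(\sqrt{\log N}\log\log N)}$ in $nN^{O(1/\log\log N)}$ time.
\end{theorem}
\begin{proof}
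For $R<B$ we have $\Delta_R<1$, and we construct $(R,k,2H^3)$-probes directly.
If $k>1/H$, use the zero assignment. Otherwise, use slope zero and an
independent uniform phase for each of the $O(nR)$ distinct windows of radius
$R$. Then (P2) is clear, and (P1) is trivial unless $y=0$ and the windows are
equal, in which case the discrepancy is zero.

Lemmas~\ref{lem:tograph} and~\ref{lem:toprobe} lead from probes for $R$ to
probes for $BR$, and multiply $\alpha$ by $6\Gamma^{11}$. Every radius up to
$N$ is reached in at most $L/\log B$ steps. Since
$\log\Gamma=O((L/\beta)\log L)$, we always have
$\alpha\le2H^3(6\Gamma^{11})^{L/\log B}=B^{O(1)}$. The time is
$nH^{O(1)}\tau=n\,2^{O(\beta)}$, because $\log B\le\beta+1$.

For each $R$ and each power of two $k$ from $2^{-L}$ to $1024R$, store $O(L)$
probes. Given $p,p'$, accept $k$ if at most a quarter of them have
$D(p,p',0)\ge1/8$. If $e_{4R}(p,p')\le k/128$, then (P1) and Markov's
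inequality bound the probability of this event for one probe by $1/8$, so $k$
is accepted w.h.p. If $e_R(p,p')>\alpha k$, then $k$ is rejected w.h.p.\ by
(P2). Returning $\lfloor\alpha k\rfloor$ for the least accepted $k$ is thus a
$256\alpha$-estimator, and Lemma~\ref{lem:cover} applies. For the last
statement, take $\beta=\lceil L/\log L\rceil$.\qed
\end{proof}

At the smallest permitted $\beta$, the factor is
$2^{O((\log N)^{2/3}(\log\log N)^{1/3})}$, and the running time is $n$ times a
quantity of the same form.

\end{document}
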